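\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\tf}{\widetilde f}
\newcommand{\tg}{\widetilde g}

\newtheorem{theorem}{Theorem}[subsection]
\renewcommand{\thetheorem}{\thesubsection.\Alph{theorem}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Linear growth of Hamiltonian flows, mean index and distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}
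\maketitle

\begin{abstract}
Polterovich proved lower bounds of order $\sqrt n$ for the differential and for
the word length of the $n$-th iterate of a non-trivial Hamiltonian
diffeomorphism of a torus. We improve them in every dimension:
\begin{itemize}
\item for an autonomous Hamiltonian, the differential grows at least linearly;
\item for an arbitrary Hamiltonian, the differential grows strictly faster than
$\sqrt n$, and the second differential grows at least linearly;
\item the word length always grows linearly.
\end{itemize}
The three linear bounds are optimal. The first extends to all closed symplectic
manifolds with $\pi_2=0$ under a mild assumption on the Hamiltonian, and the
last to all such manifolds with $c_1=0$. Linear growth of the first differential
for arbitrary Hamiltonians remains open.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Growth on symplectic tori}\label{s:tori}

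Throughout, maps and functions are $C^\infty$, and $M$ is a closed connected
manifold with a Riemannian metric. The \emph{growth sequence} of a
diffeomorphism $f$ of $M$ is
$$\Gamma_n(f)=\max\Big(\max_x|d_xf^n|,\ \max_x|d_xf^{-n}|\Big),\qquad n\in\NN .$$
For positive sequences, $a_n\succeq b_n$ means that $a_n/b_n$ is bounded away
from zero, and $a_n\sim b_n$ means that in addition $b_n\succeq a_n$.

Let $(M^{2m},\omega)$ be symplectic with $\pi_2(M)=0$. The main theorem of
Polterovich's paper \cite[1.4.A]{P} states that
\begin{equation}\label{e:P}
\Gamma_n(f)\succeq v(n)
\end{equation}
for every Hamiltonian diffeomorphism $f\ne\id$. More generally, it holds for
every $f\neq\id$ in the identity component $\Symp_0(M)$ of the symplectomorphism
group which has a fixed point of contractible type. The \emph{symplectic filling
function} $v$ is the inverse of $s\mapsto su(s)$, where $u(s)$ is the infimum of
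the uniform norms of primitives of $\omega$ on a ball of radius $s$ in the
universal cover. Thus $v(n)\sim n$ when there is a bounded primitive, while
$v(n)\sim\sqrt n$ for tori.

Every $M$ carries a Hamiltonian flow with $\Gamma_n\sim n$, and Polterovich
asked whether the bound $\Gamma_n(f)\succeq n$ can ever fail for a Hamiltonian
$f\ne\id$ when $\pi_2(M)=0$ \cite[1.4.C]{P}. It cannot fail on the 2-torus, by a
theorem of Polterovich and Sikorav \cite{PS}. Later linear bounds, due to Bae
\cite{Bae} and to Frauenfelder and Schlenk \cite{FS}, assume a bounded primitive
on the universal cover or on the manifold itself. For tori of dimension at least
four we know of no improvement of \eqref{e:P}.

By a \emph{symplectic torus} we mean $\TT=\RR^{2m}/\Lambda$, where $\RR^{2m}$
has its standard form and $\Lambda$ is any lattice. Our main result answers
Polterovich's question for flows on these manifolds.

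\begin{theorem}\label{t:flow}
Let $f$ be the time-one map of the Hamiltonian flow of a non-constant function
on a symplectic torus. Then $\Gamma_n(f)\succeq n$.
\end{theorem}

On a torus all fixed points are of contractible type \cite[1.3.B]{P}, so the
next theorem has the same hypotheses as \eqref{e:P}.

\begin{theorem}\label{t:map}
Let $f\in\Symp_0(\TT)\setminus\{\id\}$ have a fixed point. Then
\begin{itemize}
\item[\rm(i)] $\Gamma_n(f)/\sqrt n\to\infty$;
\item[\rm(ii)] $\max_x|d^2_xf^n|\succeq n$.
\end{itemize}
\end{theorem}

\noindent
Here $d^2$ is the second differential in flat coordinates. Both theorems are
proved in \S3.

\begin{example}
Let $\ell:\TT\to\RR/\ZZ$ be a non-trivial homomorphism, let $\xi$ be its
(constant) Hamiltonian vector field, and let $h$ be a non-constant function on
the circle. The time-one map of $h\circ\ell$ satisfies
$f^n(z)=z+nh'(\ell(z))\xi$. Hence $\Gamma_n(f)\sim n$ and $\max|d^2f^n|\sim n$,
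so \ref{t:flow} and \ref{t:map}(ii) are optimal.
\end{example}

\begin{remark}
These results do not settle Polterovich's question in full. We neither prove nor
disprove $\Gamma_n(f)\succeq n$ for non-autonomous maps, even on the 4-torus,
and \ref{t:map}(i) comes with no rate. See \ref{s:epi} for what is left.
\end{remark}

\subsection{Flows on manifolds with $\pi_2=0$}

The proof of \eqref{e:P} estimates the symplectic area of a loop in terms of its
length, so it is limited by the isoperimetric inequality of the universal cover.
Our linear bounds come instead from two dichotomies. In each of them, one
alternative is that the spectral norm $\gamma$ (see \ref{s:spec}) grows at the
largest possible rate. Here is the first one.

\begin{theorem}\label{t:dich}
Let $(M,\omega)$ be a closed symplectic manifold with $\pi_2(M)=0$, and let
$\{f_t\}$ be the Hamiltonian flow of a non-constant function $H$. Either
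$\Gamma_n(f_1)\succeq n$, or all of the following hold:
\begin{itemize}
\item[\rm(i)] $\gamma(f_t)=t(\max H-\min H)$ for all $t>0$;
\item[\rm(ii)] neither $\{H=\max H\}$ nor $\{H=\min H\}$ can be displaced from
itself by a Hamiltonian diffeomorphism;
\item[\rm(iii)] each of these two sets contains a point where the Hessian of $H$
vanishes.
\end{itemize}
\end{theorem}

\noindent
In particular, $\Gamma_n(f_1)\succeq n$ whenever $H$ is Morse--Bott or attains
its maximum at finitely many points, however slowly the filling function grows.
On a torus, (i) itself forces linear growth, by Shelukhin's solution \cite{Sh}
of Viterbo's conjecture. This gives Theorem \ref{t:flow}.

The main step is Proposition \ref{p:sard}: if the periods of a flow form a set
of positive measure, then some closed orbit has a Jordan block in its monodromy.
That a varying period produces such a block is classical for smooth families of
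closed orbits. We use Sard's theorem to dispense with the family, much as in the
proof that action spectra have measure zero \cite{HZ}. The passage from the
absence of closed orbits to (i) is a standard argument with action selectors;
compare \cite{FGS,CGG2}.

\subsection{Spectral norm and mean index}

The second dichotomy applies to all Hamiltonian diffeomorphisms.

\begin{theorem}\label{t:index}
Let $(M,\omega)$ be a closed symplectic manifold with $\pi_2(M)=0$, and let
$f\in\Ham(M)$. Then $\gamma(f^n)=n\gamma(f)$ for all $n\in\NN$, or $f$ has a
contractible periodic orbit with non-zero mean index.
\end{theorem}

\noindent
The proof is in \ref{s:index}. When the periodic points are isolated, orbits
with non-zero mean index are produced in the proofs of the Conley conjecture by
Hingston \cite{Hi} and Ginzburg \cite{Gi}. The use of the pair-of-pants product
in this setting is due to Ginzburg and G\"urel \cite{GG} and to \c Cineli and
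Ginzburg \cite{CG}. Our argument follows their ideas, but makes no assumption on
the set of periodic points.

\subsection{Distortion in finitely generated groups}

Write $\|g\|$ for the word length in a finitely generated group $\G$. For
$\G\subset\Ham(M)$ and $\pi_2(M)=0$, Polterovich showed that
$\|f^n\|\succeq v(n)$ for all $f\ne\id$ \cite[1.6.A]{P}; see \cite{GK} for
another proof. For the 2-torus the bound is linear, by the work of Franks and
Handel \cite{FH}. We remove the filling function when the first Chern class
vanishes.

\begin{theorem}\label{t:dist}
Let $(M,\omega)$ be a closed symplectic manifold with $\pi_2(M)=0$ and
$c_1(M)=0$ in $H^2(M;\RR)$. Let $\G\subset\Ham(M)$ be finitely generated. Then
$\|f^n\|\sim n$ for every $f\in\G\setminus\{\id\}$.
\end{theorem}

\noindent
This covers tori, as well as nilmanifolds and solvmanifolds with invariant
symplectic forms. On a torus the group need not be Hamiltonian.

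\begin{theorem}\label{t:dist2}
Let $\G\subset\Symp_0(\TT)$ be finitely generated. Then $\|f^n\|\sim n$ for
every $f\in\G$ of infinite order.
\end{theorem}

\noindent
The powers of a central element of the Heisenberg group have length of order
$\sqrt n$, so the bound $v(n)$ for tori does not exclude this group. The linear
bound does.

\begin{corollary}\label{c:nil}
For $M$ as in {\rm\ref{t:dist}}, every nilpotent subgroup of $\Ham(M)$ is
abelian.
\end{corollary}

\noindent
These three statements are proved in \S4.

\section{A review of action and index}

Subsections \ref{s:floer}--\ref{s:wind} collect known material in the form we
need. In this section $(M^{2m},\omega)$ is closed and $\pi_2(M)=0$.

\subsection{The Floer complex}\label{s:floer}

Let $H_t$ be a Hamiltonian which is 1-periodic in $t$, with vector field given
by $i_{X_H}\omega=-dH$. The same Hamiltonian regarded as $k$-periodic is denoted
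by $H^{\sharp k}$. A contractible 1-periodic orbit $x$ spanned by a disc $\Sigma$
has action
$$\A(x)=\int_0^1H_t(x(t))\,dt-\int_\Sigma\omega .$$
It also has a \emph{mean index} $\Delta(x)\in\RR$, which depends continuously on
the linearized flow along $x$ and satisfies $\Delta(x^k)=k\Delta(x)$. If $x$ is
non-degenerate, it has a Conley--Zehnder index $\mu(x)\in\ZZ$. We choose signs
so that a non-degenerate maximum of a $C^2$-small autonomous Hamiltonian has
$\mu=m$ and $\Delta>0$. If $x$ and $x^2$ are non-degenerate, then
\begin{equation}\label{e:ind}
|\mu(x)-\Delta(x)|<m,\qquad |\mu(x^2)-2\mu(x)|\le m .
\end{equation}
The first inequality is from \cite{SZ}, and the second follows from Bott's
iteration formula \cite{Lo}.

Assume that all periodic orbits of $H$ are non-degenerate, which is a
$C^\infty$-generic condition. The Floer complex $CF_*(H)$ over $\ZZ_2$ is
generated by the contractible 1-periodic orbits, graded by $\mu$ and filtered by
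$\A$. Its homology is $H_{*+m}(M;\ZZ_2)$. The pair-of-pants product
$$*:CF_m(H)\otimes CF_m(H)\to CF_m(H^{\sharp2})$$
satisfies $[M]*[M]=[M]$ in homology. We use the following refinement, see
\cite[\S3]{CGG1} and \cite{Se}.

\begin{proposition}\label{p:pants}
The product can be defined by counting curves such that a curve from $(x,y)$ to
$z$ has energy $\A(x)+\A(y)-\A(z)\ge0$. The only curves of energy zero are the
constant ones, from $(x,x)$ to $x^2$. If $\mu(x^2)=2\mu(x)-m$, the constant
curve is regular, and hence $x^2$ enters $x*x$ with coefficient $1$.
\end{proposition}

\subsection{Spectral invariants}\label{s:spec}

Let $c(H)$ be the least action level at which $[M]$ can be represented by a
cycle. This number extends by continuity to all Hamiltonians. If $H$ generates
$f$, then $\check H_t=-H_{-t}$ generates $f^{-1}$, and the \emph{spectral norm}
of $f$ is $\gamma(f)=c(H)+c(\check H)$. The following properties are standard
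\cite{Sch,FGS}.
\begin{itemize}
\item[(S1)] $c(H)=\A(x)$ for some contractible 1-periodic orbit $x$ with
$0\le\Delta(x)\le2m$.
\item[(S2)] $c(H)-c(K)\le\int_0^1\max(H_t-K_t)\,dt$.
\item[(S3)] $c(H)=\max H$ if $H$ is autonomous and $C^2$-small.
\item[(S4)] $\gamma(f)$ depends only on $f$, is positive for $f\ne\id$, and
satisfies $\gamma(fg)\le\gamma(f)+\gamma(g)$.
\item[(S5)] If an open set $U$ is displaced by a Hamiltonian diffeomorphism,
then $c$ is bounded above on the Hamiltonians supported in $U$.
\end{itemize}
The index bound in (S1) follows from \eqref{e:ind} for generic $H$, where
$\mu(x)=m$, and in general by passing to a limit.

\subsection{Displacement on the torus}\label{s:disp}

Let $\tg$ be a lift of $g\in\Symp_0(\TT)$ to $\RR^{2m}$. The displacement
$D(\tg)=\tg-\id$ is a function $\TT\to\RR^{2m}$. Denote its mean value by
$\overline D(\tg)$. Since
\begin{equation}\label{e:coc}
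D(\tg\widetilde h)=D(\tg)\circ h+D(\widetilde h)
\end{equation}
and $h$ preserves volume, $\overline D$ is a homomorphism. The flux of a
symplectic isotopy whose lift ends at $\tg$ is
$\pm\,\omega(\overline D(\tg),\cdot)$. Every lift of $g$ arises from some
isotopy, because one can compose with loops of translations. By Banyaga's
theorem \cite{Ba}, $g$ is therefore Hamiltonian if and only if it has a lift
with $\overline D=0$. This lift is the one defined by any Hamiltonian isotopy
to $g$.

Put
$$R(g)=\max_{\TT}|D(\tg)-\overline D(\tg)| .$$
This does not depend on the lift, and $R(gh)\le R(g)+R(h)$ by \eqref{e:coc}. Let
$\rho$ be the diameter of $\TT$. Both $D(\tg)-\overline D(\tg)$ and its
differential have mean zero, so
\begin{equation}\label{e:R}
R(g)\le2\rho\,\Gamma_1(g),\qquad R(g)\le\rho^2\max|d^2g| .
\end{equation}

\begin{proposition}\label{p:vit}
There is a constant $C$ such that $\gamma(g)\le C\,R(g)$ for all
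$g\in\Ham(\TT)$.
\end{proposition}

\begin{proof}
Shelukhin's theorem \cite{Sh} provides a constant $C$ such that, over any field,
the spectral distance between two closed exact Lagrangians in the unit codisc
bundle of a torus is at most $C$. By rescaling the fibres, the bound for the
codisc bundle of radius $r$ is $Cr$.

Let $X=(\RR^{2m}\times\RR^{2m})/\Lambda$, with the diagonal action and the form
$(-\omega)\oplus\omega$. The map
$$(z,z')\mapsto\big(\tfrac12(z+z'),\ \omega(z'-z,\cdot)\big)$$
identifies $X$ symplectically with $T^*\TT$. It takes the diagonal to the zero
section $O$. It takes the graph of the lift with $\overline D=0$ to an exact
Lagrangian $L$ which lies in the codisc bundle of radius $R(g)$.

The filtered Floer complex of a Hamiltonian generating $g$ is identified with
the Lagrangian Floer complex of the diagonal and the graph of $g$ in
$\TT\times\TT$, in the trivial homotopy class of paths. This identification
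preserves spectral invariants \cite{LZ}. The generators and strips of the
Lagrangian complex lift bijectively to the covering $X\to\TT\times\TT$. The
lifted strips have bounded energy and thus stay in a compact set, so the choice
of almost complex structure at infinity plays no role. Hence $\gamma(g)$ is the
spectral distance between $L$ and $O$, which is at most $C\,R(g)$.
\end{proof}

\subsection{Winding of the differential}\label{s:wind}

The following construction goes back to Ruelle \cite{Ru} and to Barge and Ghys
\cite{BG}. Assume that $c_1(M)=0$ in $H^2(M;\RR)$. Choose a compatible almost
complex structure $J$ and a unitary trivialization of a power
$(\det TM)^{\otimes k}$. On a torus take the constant ones, with $k=1$.

Split a symplectic linear map between tangent spaces as $A=A'+A''$, where $A'$
is complex linear and $A''$ is antilinear. The identity
$\omega(Av,AJv)=\omega(v,Jv)$ reads $|A'v|^2-|A''v|^2=|v|^2$. So $A'$ is
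invertible, $|A'^{-1}|\le1$ and $|A''A'^{-1}|<1$. Applying this to the transpose
of $A$ gives $|A'^{-1}A''|<1$. Consequently
\begin{equation}\label{e:Z}
(AB)'=A'(1+Z)B',\qquad Z=A'^{-1}A''B''B'^{-1},\qquad |Z|<1 .
\end{equation}

Given a symplectic isotopy $\{g_t\}$ from $\id$ to $g$, define $w(g,x)$ by
requiring that $-\pi k\,w(g,x)$ be the increment of the argument of the non-zero
complex number $(\det(d_xg_t)')^k$. Another isotopy changes $w(g,\cdot)$ by a
continuous function with values in $\frac2k\ZZ$. This function is constant, and
it is zero if the isotopies are homotopic. The eigenvalues of $1+Z$ in
\eqref{e:Z} have positive real part. So, for the product isotopy,
\begin{equation}\label{e:qm}
|w(gh,x)-w(g,hx)-w(h,x)|\le m/2 .
\end{equation}
Thus
$$W(g)=\max_xw(g,x)-\min_xw(g,x)$$
depends only on $g\in\Symp_0(M)$, and
\begin{equation}\label{e:W}
W(gh)\le W(g)+W(h)+m .
\end{equation}
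On a torus, $dw=-\frac1\pi\,\mathrm{Im}\,\mathrm{tr}(A'^{-1}dA')$ with
$A=d_xg$. Since $|A'^{-1}|\le1$, we get
\begin{equation}\label{e:W2}
W(g)\le m\rho\,\max|d^2g| .
\end{equation}

The argument of $\det A'$ equals that of the determinant of the unitary factor
in the polar decomposition of $A$. Hence, if the orbit of a fixed point $x$ of
$f$ is contractible, $\lim_jw(f^j,x)/j$ is its mean index \cite{BG,SZ}. By
\eqref{e:qm},
\begin{equation}\label{e:wD}
|w(f,x)-\Delta(x)|\le m/2 .
\end{equation}

\begin{lemma}\label{l:wind}
Assume $c_1(M)=0$ in $H^2(M;\RR)$. If $f\in\Ham(M)$ has a contractible periodic
orbit with non-zero mean index, then $\liminf W(f^n)/n>0$.
\end{lemma}

\begin{proof}
Let $H$ generate $f$, and compute $w(f^n,\cdot)$ with the flow of $H$. Let the
orbit start at $x$ and have period $q$ and mean index $\Delta\ne0$. By
\eqref{e:qm} and \eqref{e:wD}, $w(f^n,x)=n\Delta/q+O(1)$. By (S1) for
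$H^{\sharp n}$ and \eqref{e:wD}, there is a point $y_n$ with
$|w(f^n,y_n)|\le3m$. Hence $W(f^n)\ge n|\Delta|/q-O(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:index}}\label{s:index}

\begin{lemma}\label{l:double}
If all contractible $2$-periodic orbits of $H$ have mean index zero, then
$c(H^{\sharp2})\ge2c(H)$.
\end{lemma}

\begin{proof}
Let $K$ be a 1-periodic Hamiltonian which is $C^\infty$-close to $H$ and has
only non-degenerate periodic orbits. By (S2), it suffices to prove the
inequality for $K$. As $K\to H$, the contractible 2-periodic orbits of $K$
accumulate only on those of $H$. We may therefore assume that they all have
$|\Delta|<1$. By \eqref{e:ind} they all have $\mu\le m$, so
$$CF_{m+1}(K^{\sharp2})=0 .$$
In particular, $[M]$ is represented by a unique cycle in $CF_m(K^{\sharp2})$.

Let $\sigma\in CF_m(K)$ represent $[M]$. The unique cycle above is then
$\sigma*\sigma$. Let $x$ be an orbit of largest action in $\sigma$, so that
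$\A(x)\ge c(K)$. We have $\mu(x^2)\le m$, and $\mu(x^2)\ge2\mu(x)-m=m$ by
\eqref{e:ind}. Hence $\mu(x^2)=2\mu(x)-m$.

If $y$ and $y'$ enter $\sigma$, a curve from $(y,y')$ to $x^2$ has energy
$\A(y)+\A(y')-2\A(x)\le0$. By Proposition \ref{p:pants} it is constant,
$y=y'=x$, and it contributes $1$. So $x^2$ enters $\sigma*\sigma$, and
$c(K^{\sharp2})\ge\A(x^2)\ge2c(K)$.
\end{proof}

Now let $H$ generate $f$, and suppose that all its contractible periodic orbits
have mean index zero. The same holds for $\check H$, whose orbits are those of
$H$ run backwards. Applying the lemma to the iterates of $H$ and $\check H$, we
get $\gamma(f^{2^j})\ge2^j\gamma(f)$ for all $j$. If $n\le2^j$, then (S4) gives
$$2^j\gamma(f)\le\gamma(f^{2^j})\le\gamma(f^n)+(2^j-n)\gamma(f).$$
Thus $\gamma(f^n)\ge n\gamma(f)$, and the opposite inequality also follows from
(S4). \qed

\section{Proofs of lower bounds for growth}

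\subsection{Periods and Jordan blocks}

Let $\{f_t\}$ be the flow of a vector field $X$ on a closed manifold $M$. No
symplectic structure is needed in this subsection. Put
$$Y=\{(x,t)\in M\times(0,\infty): f_tx=x,\ X(x)\ne0\},$$
and let $\Per\subset(0,\infty)$ be the projection of $Y$. This is the set of
periods, not necessarily minimal, of non-constant closed orbits.

\begin{proposition}\label{p:sard}
If $\Per$ has positive Lebesgue measure, then there are $(x,t)\in Y$ and
$v\in T_xM$ with
\begin{equation}\label{e:J}
d_xf_t(v)=v+X(x).
\end{equation}
Consequently $\Gamma_n(f_1)\succeq n$.
\end{proposition}

\begin{proof}
Suppose that \eqref{e:J} has no solutions. For $p=(x,t)\in Y$ consider the
linear map
$$L_p:T_xM\times\RR\to T_xM,\qquad L_p(v,s)=d_xf_t(v)-v+sX(x).$$
If $L_p(v,s)=0$ with $s\ne0$, then $-v/s$ solves \eqref{e:J}. So
\begin{equation}\label{e:ker}
\ker L_p\subset\{s=0\}\qquad\text{for all }p\in Y .
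\end{equation}

Let $Y_r$ be the set of those $p\in Y$ for which $L_p$ has rank $r$, and fix
$p_0=(x_0,t_0)\in Y_r$. In local coordinates at $x_0$, the map
$F(x,t)=f_tx-x$ is defined on a neighbourhood $U$ of $p_0$, and $d_pF=L_p$ for
$p\in Y\cap U$. Choose $r$ components of $F$ whose differentials are independent
at $p_0$. After shrinking $U$, their common zero set is a smooth submanifold
$S\subset U$ of codimension $r$ which contains $Y\cap U$.

For $p\in Y_r\cap U$ we have $\ker L_p\subset T_pS$. Both spaces have
codimension $r$, so they coincide. By \eqref{e:ker}, $p$ is a critical point of
the function $t$ restricted to $S$. By Sard's theorem, the projection of
$Y_r\cap U$ to the $t$-axis has measure zero. Each $Y_r$ is covered by countably
many such neighbourhoods. Hence $\Per$ has measure zero, a contradiction.

Since $d_xf_t$ fixes $X(x)$, equation \eqref{e:J} gives
$d_xf_{kt}(v)=v+kX(x)$ for all $k\in\NN$. Take $k=\lfloor n/t\rfloor$ and write
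$f_{kt}=f_{kt-n}\circ f_n$. Then
$$k|X(x)|-|v|\le|v|\cdot\Gamma_n(f_1)\cdot\max_{0\le s\le t}\max_M|df_{-s}| .$$
As $\Gamma_n\ge1$, this shows that $\Gamma_n(f_1)\succeq n$.
\end{proof}

\subsection{Proof of Theorem \ref{t:dich}}

Suppose that $\Gamma_n(f_1)\succeq n$ fails. By Proposition \ref{p:sard}, the
complement of $\Per$ is dense in $(0,\infty)$. For $t\notin\Per$, the 1-periodic
orbits of $tH$ are the critical points of $H$. So, by (S1), $c(tH)/t$ is a
critical value of $H$.

The critical values form a compact set of measure zero, and $c(tH)/t$ is
continuous in $t$ by (S2). Hence $c(tH)/t$ is a critical value for every $t>0$,
and therefore it is constant. By (S3),
\begin{equation}\label{e:lin}
c(tH)=t\max H\qquad\text{for all }t>0 .
\end{equation}
The flow of $-H$ has the same growth sequence, so \eqref{e:lin} also holds for
$-H$. This proves (i). For the same reason it suffices to prove (ii) and (iii)
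for the set $Q=\{H=\max H\}$.

Suppose that $Q$ is displaceable. Then so is a neighbourhood $U$ of $Q$. Choose
$\delta>0$ and a function $F$ supported in $U$ with $H\le\max H-\delta+F$. By
(S2) and (S5),
$$c(tH)\le t(\max H-\delta)+c(tF)\le t(\max H-\delta)+\mathrm{const}.$$
This contradicts \eqref{e:lin}, and proves (ii).

For $x\in Q$, let $B_x$ be the linearization of $X_H$ at $x$, and let $\nu(x)$
be the sum of the absolute values of its eigenvalues. As an orbit of $tH$, the
point $x$ has mean index $t\nu(x)/2\pi$. Indeed, if the Hessian is negative
definite, the linearized flow is conjugate to a sum of plane rotations in the
same direction, and the semidefinite case follows by continuity. By (S1) and
\eqref{e:lin}, for each $t\notin\Per$ there is a point $x\in Q$ with
$t\nu(x)/2\pi\le2m$. Letting $t\to\infty$ and using compactness of $Q$, we find
$x\in Q$ with $\nu(x)=0$. Then $B_x$ is nilpotent, and $d_xf_n=e^{nB_x}$ is a
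polynomial in $n$. It must be constant, since otherwise
$\Gamma_n(f_1)\succeq n$. Hence $B_x=0$, which proves (iii). \qed

\subsection{Proof of Theorem \ref{t:flow}}

Suppose that $\Gamma_n(f)\succeq n$ fails. Combining \ref{t:dich}(i),
Proposition \ref{p:vit} and \eqref{e:R}, we get
$$n(\max H-\min H)=\gamma(f^n)\le C\,R(f^n)\le2C\rho\,\Gamma_n(f).$$
Since $H$ is not constant, this is a contradiction. \qed

\subsection{Proof of Theorem \ref{t:map}}

Let $\tf$ be a lift of $f$ which has a fixed point, and put $D_n=D(\tf^n)$. The
function $D_n$ has a zero and has mean value $n\overline D(\tf)$. Hence
$R(f^n)\ge n|\overline D(\tf)|$. If $\overline D(\tf)\ne0$, both claims follow
from \eqref{e:R}. So assume that $\overline D(\tf)=0$. Then $f$ is Hamiltonian,
$\tf$ is the lift defined by a Hamiltonian isotopy, and $R(f^n)=\max|D_n|$.

\medskip\noindent
{\bf Proof of (i).} We start from the area identity of
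\cite[2.1.B--2.1.D]{P}. There are fixed points $x,y$ of $\tf$ and a number
$\delta\ne0$ with the following property. If $\sigma$ is the segment from $x$ to
$y$, then the loop formed by $\tf^n\sigma$ and $\sigma$ bounds symplectic area
$n\delta$. Let $b=|x-y|$. This loop has length at most $2b\Gamma_n(f)$ and lies
within distance $b+R(f^n)$ of $x$. Integrating the primitive
$\frac12\omega(z-x,\cdot)$ over it gives
\begin{equation}\label{e:area}
n|\delta|\le b\,\Gamma_n(f)\big(b+R(f^n)\big).
\end{equation}

Suppose that $\Gamma_{n_i}(f)=O(\sqrt{n_i})$ for a sequence $n_i\to\infty$. The
functions $E_i=D_{n_i}/\sqrt{n_i}$ on $\TT$ are uniformly Lipschitz and have
mean zero. After passing to a subsequence, they converge uniformly to a function
$E$. By \eqref{e:coc},
$$D_n\circ f-D_n=D_1\circ f^n-D_1 ,$$
and the right side is bounded independently of $n$. Hence $E\circ f=E$.

We claim that $E=0$. Suppose that $e=E(z)\ne0$, and fix $i$ with
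$\max|E_i-E|\le|e|/2$. Since $E$ equals $e$ on the whole orbit of $z$, for every
$k$ we have
$$|D_{kn_i}(z)|=\sqrt{n_i}\,\Big|\sum_{j=0}^{k-1}E_i(f^{jn_i}z)\Big|
\ge\tfrac12k\sqrt{n_i}\,|e| .$$
The sequence $R(f^n)$ is subadditive, so $R(f^n)/n$ has a limit, and this limit
is positive. By \eqref{e:R}, $\Gamma_n(f)\succeq n$, contrary to our assumption.
The claim follows.

Thus $R(f^{n_i})=o(\sqrt{n_i})$. Now \eqref{e:area} gives
$n_i|\delta|=o(n_i)$, which is impossible.

\medskip\noindent
{\bf Proof of (ii).} Apply Theorem \ref{t:index}. In the first case,
Proposition \ref{p:vit} and \eqref{e:R} give
$$n\gamma(f)\le C\rho^2\max|d^2f^n| ,$$
and $\gamma(f)>0$. In the second case, Lemma \ref{l:wind} and \eqref{e:W2} give
$\liminf\frac1n\max|d^2f^n|>0$. Finally, $d^2f^n$ cannot vanish identically for
any $n$, since it would then vanish for all multiples of $n$. \qed

\section{Proofs of lower bounds for distortion}

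The sequence $\|f^n\|$ is subadditive. To prove $\|f^n\|\sim n$, it is therefore
enough to show that $\lim\|f^n\|/n>0$.

\subsection{Proof of Theorem \ref{t:dist} and Corollary \ref{c:nil}}

By (S4) and \eqref{e:W}, there is a constant $\kappa$ such that
$$\gamma(g)\le\kappa\|g\|,\qquad W(g)\le\kappa\|g\|\qquad\text{for all }g\in\G .$$
Let $f\in\G\setminus\{\id\}$. By Theorem \ref{t:index} and Lemma \ref{l:wind},
at least one of the sequences $\gamma(f^n)$ and $W(f^n)$ grows linearly. This
proves the theorem.

A non-abelian nilpotent group contains elements $a,b$ whose commutator $f$ is
central and non-trivial. Then $f^{k^2}=[a^k,b^k]$, so $\|f^{k^2}\|\le4k$ in the
group generated by $a$ and $b$. By the theorem this cannot happen in $\Ham(M)$.
\qed

\subsection{Proof of Theorem \ref{t:dist2}}

The mean displacement defines a homomorphism $\G\to\RR^{2m}/\Lambda$. Its image
is a finitely generated abelian group, and in such a group the word length of
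the powers of an element of infinite order grows linearly. So we are done if the
image of $f$ has infinite order.

Otherwise some power $f^q$ is Hamiltonian by \ref{s:disp}, and $f^q\ne\id$. As
$\|f^{qn}\|\le q\|f^n\|$, we may replace $f$ by $f^q$. The quantities $R$ and
$W$ are defined on all of $\Symp_0(\TT)$. By subadditivity of $R$ and
\eqref{e:W}, both are bounded on $\G$ by a multiple of the word length. By
Theorem \ref{t:index}, Proposition \ref{p:vit} and Lemma \ref{l:wind}, at least
one of the sequences $R(f^n)$ and $W(f^n)$ grows linearly. \qed

\subsection{Epilogue}\label{s:epi}

Two things separate our results from the bound $\Gamma_n(f)\succeq n$ for all
Hamiltonian $f\ne\id$ on all closed manifolds with $\pi_2=0$.

The first is Proposition \ref{p:vit}, which we have only for tori. On other
manifolds we cannot treat flows that satisfy (i)--(iii) of Theorem \ref{t:dich}.

The second is that the periods of a map are integers, so Proposition
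\ref{p:sard} says nothing about maps. Our results do restrict a possible
counterexample $f$ on a torus. No iterate of $f$ is autonomous. We have
$R(f^n)=o(n)$, so $f$ has a contractible periodic orbit with non-zero mean
index. The differential of $f^n$ then winds linearly in $n$ along some segment
of bounded length, although its norm is $o(n)$ along a subsequence. We do not
know whether this can happen.

\end{document}
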